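\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\SW}{\mathit{SW}}

\title[Infinitely many exotic Stein fillings]{Infinitely many exotic Stein fillings from any 2-handlebody}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~57R55, Secondary~57K43, 57R65}
\keywords{4-manifold; cork; Stein filling; contact manifold; exotic embedding}

\begin{document}

\begin{abstract}
We show that every $4$-dimensional oriented handlebody $X$ without 3- and 4-handles contains infinitely many mutually homeomorphic but non-diffeomorphic Stein fillings of a single contact $3$-manifold, each of which is included in $X$ by a homotopy equivalence. Nothing is assumed about $b_2(X)$. In particular, some contact homology sphere has infinitely many exotic contractible Stein fillings. If some covering space of $X$ has non-zero second homology, the interiors of the fillings are also mutually non-diffeomorphic. A key step is to realize the twist of Gompf's infinite order cork by a contactomorphism.
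\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A central question about smooth $4$-manifolds is how many exotic (homeomorphic but non-diffeomorphic) copies a given topological type can have. We study this question for compact Stein $4$-manifolds, whose smooth topology is strongly constrained. For instance, the $4$-ball is the only one bounded by $S^3$. Throughout, a \textit{$2$-handlebody} is a compact connected oriented $4$-manifold built from $0$-, $1$- and $2$-handles. Every compact Stein $4$-manifold is one.\smallskip

Akbulut and Yasui~\cite{AY1} proved that the fundamental group, the homology, the boundary homology and the intersection form of any $2$-handlebody $X$ with $b_2(X)\geq 1$ are shared by arbitrarily large \emph{finite} families of exotic Stein $4$-manifolds. Their construction does not give a common contact boundary. Infinite families of exotic Stein fillings of one contact $3$-manifold were found by Akhmedov-Etnyre-Mark-Smith~\cite{AEMS}, and with $b_2=2$ in~\cite{AY2}. Yasui~\cite{Y1} obtained such families with the invariants of $X\#S^2\times S^2$ or $X\#\mathbf{CP}^2\#\overline{\mathbf{CP}^2}$, for any $X$. He later removed the extra summand~\cite{Y2}, but that theorem does not provide Stein structures.\smallskip

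Less is known for $b_2=0$. There are exotic \emph{pairs} of contractible Stein manifolds (Akbulut-Yildiz~\cite{AYi}, see also~\cite{HMP}). Building on work of Baykur~\cite{Ba}, Ozbagci~\cite{O1} recently found contact $3$-manifolds with infinitely many rational homology ball Stein fillings, which are distinguished by their fundamental groups. Teng~\cite{Te} showed that Gompf's infinite order cork $C(1,1;-1)$ \cite{G2} is Stein, and asked whether its twist is a contactomorphism.\smallskip

Our main result makes the families of \cite{AY1} infinite, gives them a common contact boundary, and removes the hypothesis on $b_2$.

\begin{theorem}\label{th:main}
Let $X$ be any $2$-handlebody. Then there are a closed hyperbolic $3$-manifold $M$, a contact structure $\xi$ on $M$, and infinitely many $2$-handlebodies $X_i\subset \Int X$ $(i\geq 0)$ with the following properties.\smallskip\\
$(1)$ Each inclusion $X_i\subset X$ is a homotopy equivalence, and $X-\Int X_i$ is a homology cobordism. Thus $X_i$ and $X$ have isomorphic fundamental groups, homology groups, boundary homology groups and intersection forms.\smallskip\\
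$(2)$ The $X_i$ $(i\geq 0)$ are mutually homeomorphic, but mutually non-diffeomorphic for any orientations.\smallskip\\
$(3)$ Every $X_i$ $(i\geq 1)$ is a Stein filling of $(M,\xi)$.\smallskip\\
$(4)$ $X$ embeds into $X_0$ by a homotopy equivalence.\smallskip\\
$(5)$ Suppose that some covering space of $X$ has non-zero second homology $($for example, $b_2(X)\geq 1$ or $\pi_2(X)\neq 0)$. Then no embedding $X_i\to X_j$ $(i,j\geq 1,\ i\neq j)$ is a homotopy equivalence, and the interiors of the $X_i$ $(i\geq 0)$ are mutually non-diffeomorphic.
\end{theorem}

One cannot ask the $X_i$ to be homeomorphic to $X$, as the $4$-ball shows. To our knowledge, no infinite family of exotic Stein $4$-manifolds with $b_2\leq 1$ was previously known, even without a condition on the contact structures.

\begin{corollary}\label{cor:small}
$(1)$ There is a contact homology $3$-sphere with infinitely many mutually homeomorphic but non-diffeomorphic contractible Stein fillings.\smallskip\\
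$(2)$ Every integral symmetric bilinear form of positive rank is the intersection form of infinitely many mutually homeomorphic simply connected Stein fillings of one contact $3$-manifold whose interiors are mutually non-diffeomorphic.
\end{corollary}

When $X$ itself is Stein, there is a second family which behaves in the opposite way to Theorem~\ref{th:main}.(5): its members all embed into one another.

\begin{theorem}\label{th:sandwich}
Let $X$ be a compact Stein $4$-manifold. Then there are $X_i$ $(i\geq 1)$ satisfying $(1)$--$(3)$ of Theorem~\ref{th:main}, and embeddings $X\to X_i$, such that each composition $X\to X_i\subset X$ is homotopic to the identity. In particular, every $X_i$ has the same minimal genus function as $X$.
\end{theorem}

The construction also gives exotic embeddings. Finite families of this kind are due to \cite{AY1}, and infinite ones to \cite{Y2}. The new point is that infinitely many of the complements are Stein fillings of one contact manifold.

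\begin{theorem}\label{th:embedding}
Let $X$ be a $2$-handlebody in the interior of a compact connected oriented $4$-manifold $Z$, and put $Y=Z-\Int X$ and $Y_i=Z-\Int X_i$ $(i\geq 0)$. The $X_i$ of Theorem~\ref{th:main} can be chosen so that the following hold.\smallskip\\
$(1)$ The $Y_i$ are mutually diffeomorphic, and have the fundamental group, homology groups, boundary homology groups and intersection form of $Y$.\smallskip\\
$(2)$ The pairs $(Z,Y_i)$ are mutually homeomorphic but non-diffeomorphic.
\end{theorem}

Our starting point is the following. For the Stein structure constructed here, it answers Teng's question about $C(1,1;-1)$ affirmatively.

\begin{theorem}\label{th:contact cork}
For each $m\leq -1$, Gompf's cork $C(1,1;m)$ has a Stein structure for which the cork twist is isotopic to a contactomorphism of the boundary.
\end{theorem}

The proof of Theorem~\ref{th:main} goes as follows. We first make $X$ Stein by the $W^+$-modifications of \cite{AY1}. We then tie copies of Gompf's cork into the $2$-handles, by an operation modelled on those modifications. Twisting these copies preserves the contact boundary, and acts on a suitable closed $4$-manifold as knot surgery. (Legendrian surgery on the images of a knot under the powers of a contactomorphism was used in \cite{O2} to produce infinitely many fillings.) Finally we attach an invertible cobordism, following the idea of Akbulut-Ruberman~\cite{AR} and its Stein version in~\cite{AYi}. The interiors are distinguished by Seiberg-Witten invariants modulo primes. We do not know whether the interiors are distinct when the hypothesis of (5) fails, for example when $X$ is contractible.\smallskip

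Sections~\ref{sec:cork} and~\ref{sec:stein} treat the smooth and the contact topology of Gompf's cork, and prove Theorem~\ref{th:contact cork}. Section~\ref{sec:modification} introduces the modifications. Section~\ref{sec:main} gives the construction and proves the remaining results, apart from the claims on interiors, which are proved in Section~\ref{sec:interior}. Section~\ref{sec:example} contains examples.

\section{Corks}\label{sec:cork}
Manifolds and embeddings are smooth, and homology has integer coefficients. We write $I=[-1,1]$ and $S^1=\R/\Z$, and $\nu$ denotes an open tubular neighborhood.

\begin{definition}
Let $E$ be a compact contractible $4$-manifold embedded in a $4$-manifold $X$, and let $g$ be an orientation-preserving diffeomorphism of $\partial E$. The \textit{twist of $X$ along $(E,g)$} is obtained by cutting out $E$ and regluing it by $g$. By Freedman's theorem~\cite{Fr}, $g$ extends to a homeomorphism of $E$. So the twist is homeomorphic to $X$ by a map which is the identity outside $E$. We use such maps to identify homology groups.
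\end{definition}

We recall Gompf's construction~\cite[Section~2]{G2} in coordinates, because we need to follow a certain disk through it.

Let $\HH=S^1\times[-2,2]^2$ be the solid torus with coordinates $(x,y,z)$. Choose a smooth function $\eta\colon S^1\to[0,1]$ which vanishes near $0$ and is positive at $1/2$. The curves
\[
\alpha_\pm(x)=(x,\ \pm\sin 2\pi x,\ \pm\eta(x))
\]
meet only at the origin, where they cross in the plane $z=0$. Let $\Sigma$ be the union of two thin bands around them, transverse to $\partial_z$ and horizontal near the origin. It is a once-punctured torus. Thicken it vertically to $I\times\Sigma\subset\HH$. We use the following objects.
\begin{itemize}
\item The meridian disk $D=\{x=0\}$. It meets $\Sigma$ in one arc $a$, a diagonal of the square in which the two bands overlap.
\item The vertical annuli $A_\pm$ joining $\{\pm1\}\times\alpha_\pm$ to the faces $z=\pm2$.
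\item A point $b\in\Sigma$ close to a corner of that square which is not on $a$, and the vertical arc $\gamma$ joining $\{1\}\times b$ to the face $z=2$.
\end{itemize}
The annuli and $\gamma$ meet $I\times\Sigma$ only at their ends, and $\gamma$ misses $A_\pm\cup D$.

Fix distinct points $\theta_0,\theta_+,\theta_-\in S^1$. Orient $\Sigma\times S^1$ as the face $\{1\}\times\Sigma\times S^1$ of $I\times\Sigma\times S^1$. Let $P$ be the result of surgery on $\Sigma\times S^1$ along $\alpha_\pm\times\theta_\pm$, with framings $\mp1$ relative to the fibers. Then $P$ is a $\Sigma$-bundle over $S^1$ whose monodromy is a product of Dehn twists of opposite signs along $\alpha_+$ and $\alpha_-$. Thus $P$ is the exterior of the figure-eight knot, with longitude $\partial\Sigma$ and meridian $b\times S^1$.

\begin{definition}
Let $C(m)$ be obtained from $I\times P$ by attaching a $2$-handle along $\{1\}\times b\times S^1$ with framing $m$ relative to the product framing. This is Gompf's contractible manifold $C(1,1;m)$. Let $f$ be the diffeomorphism of $\partial C(m)$ which is a Dehn twist of the annulus $I\times\partial\Sigma$ times $\id_{S^1}$ on $I\times\partial P$, and the identity elsewhere. Put
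\[
\Delta=I\times a\times\theta_0,\qquad L=\partial\Delta,\qquad C=C(-2).
\]
\end{definition}

Let $N$ be obtained from $\HH\times S^1=T^2\times D^2$ by attaching three $2$-handles: two along $(A_\pm\cap\partial\HH)\times\theta_\pm$ with framing $-1$, and one along $(\gamma\cap\partial\HH)\times S^1$ with framing $-2$. The framings are relative to the product framing of $T^3$. Put $S=\partial D\times\theta_0$. Let $F\subset\partial N$ be a torus $(\text{curve})\times S^1$, where the curve is parallel to $A_\pm\cap\partial\HH$ and misses $\gamma$. Then $F$ is isotopic to the core torus of $\HH\times S^1$, and it meets $S$ transversely in one point.

\begin{proposition}[cf.\ Gompf~\cite{G2}]\label{prop:gompf}
There is an embedding $C\subset\Int N$ with the following properties.\smallskip\\
$(1)$ The disk $D\times\theta_0$ meets $C$ exactly in $\Delta$.\smallskip\\
$(2)$ The twist of $N$ along $(C,f^k)$ is the Fintushel-Stern knot surgery on the core torus by a knot with Alexander polynomial
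\[
\Lambda_k(t)=1+\varepsilon k\,(t-2+t^{-1}),
\]
where $\varepsilon=\pm1$ is a fixed sign.
\end{proposition}
\begin{proof}
Extend the three handles of $N$ along $A_\pm\times\theta_\pm$ and $\gamma\times S^1$. We obtain disjoint $2$-handles $h_\pm$ and $h_0$ attached to $I\times\Sigma\times S^1$ along $\{\pm1\}\times\alpha_\pm\times\theta_\pm$ and $\{1\}\times b\times S^1$, with framings $-1$ and $-2$. The core of $h_\pm$ and the annulus $I\times\alpha_\pm\times\theta_\pm$ form a disk. Adding $h_\pm$ and deleting a neighborhood of this disk has the effect of $I\times(\text{surgery on }\alpha_\pm\times\theta_\pm)$. The two faces are oppositely oriented, so doing this for both signs gives $I\times P$. Adding $h_0$ gives $C$. All these handles and disks miss $D\times\theta_0$, which proves (1).

The twist by $f^k$ slits $\HH$ along $I\times\partial\Sigma$, reglues by $k$ Dehn twists, and takes the product with $S^1$. So it replaces $\HH$ with the result of $\pm1/k$-surgery on $\partial\Sigma$. View $\HH$ as the exterior of an unknot in $S^3$, with the annuli $\{z=\text{const}\}$ flat. Then $\Sigma$ is a plumbing of two unknotted untwisted annuli, so $\partial\Sigma$ is unknotted. It is also null-homologous in $\HH$. Hence the surgery turns $\HH$ into the exterior of a knot (a twist knot) with longitude $\partial D$.

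Cutting $\Sigma$ along $a$ gives an annulus in the ball $\HH-\nu D$ whose core has a projection with one crossing. Its boundary components therefore have linking number $\pm1$. So consecutive lifts of $\partial\Sigma$ to the infinite cyclic cover of $\HH$ link once, and other pairs of lifts are unlinked. The surgery description of the Alexander polynomial \cite[Chapter~7]{Ro} now gives $\Lambda_k$.
\end{proof}

The second claim below is the reason for choosing an even framing. It is known, cf.\ \cite{Tan}, \cite{AuR}.

\begin{lemma}\label{lem:double}
$(1)$ $\pi_1(C-\Delta)\cong\Z$.\smallskip\\
$(2)$ $C\cup_{f^k}-C$ is diffeomorphic to $S^4$ for every $k\in\Z$.
\end{lemma}
\begin{proof}
(1) Let $u,w$ be the generators of $\pi_1(\Sigma,b)$ parallel to $\alpha_+,\alpha_-$, oriented so that $c=uw^{-1}$ generates $\pi_1(\Sigma-a,b)$. For one of the two orientations of $\Sigma$, the right-handed Dehn twists $t_\pm$ along $\alpha_\pm$ act by
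\[
t_+\colon u\mapsto u,\ w\mapsto wu,\qquad t_-\colon u\mapsto uw^{-1},\ w\mapsto w.
\]
Let $\psi$ be the monodromy of $P$, read from $\theta_0$. The space $P-(a\times\theta_0)$ is obtained from $\Sigma\times[0,1]$ by gluing the ends only along $\Sigma-a$. So its group is $\langle u,w,\mu\mid \mu c\mu^{-1}=\psi(c)\rangle$, where $\mu=b\times S^1$. The $2$-handle kills $\mu$. The remaining relation has the form $t_+^{\delta}(c)=t_-^{\delta}(c)$ with $\delta=\pm1$. It reads $w^{-1}=uw^{-2}$ if $\delta=1$, and $u^2w^{-1}=u$ if $\delta=-1$. In both cases it says $u=w$.

(2) The $2$-handle of $C(m)$ and its mirror image form a copy of $S^2\times D^2$. Hence $C(m)\cup_{f^k}-C(m)$ is obtained from the twisted double of $I\times P$ by surgery on a circle, and it depends only on the parity of $m$. Now $C(0)\cong I\times D^3$, since a $3$-dimensional $2$-handle along the meridian turns $P$ into a ball. By Cerf's theorem every twisted double of $D^4$ is $S^4$.
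\end{proof}

\section{Stein $4$-manifolds and contact $3$-manifolds}\label{sec:stein}
We use the following standard results. A \textit{Stein $2$-handle} is one attached along a Legendrian knot with framing one less than the contact framing.

\begin{theorem}[\cite{E}, \cite{G1}, {\cite[Theorem~1.1]{CE}}]\label{th:eliashberg}
$(1)$ Up to deformation, Stein structures extend over $1$-handles and Stein $2$-handles, and every compact Stein $4$-manifold is built from such handles. The new contact boundary depends only on the old one and on the attaching data.\smallskip\\
$(2)$ Every Weinstein domain is Weinstein homotopic to a Stein domain. In particular, it is a Stein filling of its contact boundary.
\end{theorem}

\begin{theorem}[\cite{LM}, \cite{AO}, see {\cite[Theorem~3.6]{AY1}}]\label{th:closing}
Every compact Stein $4$-manifold embeds, preserving orientation, into a closed simply connected symplectic $4$-manifold with $b_2^+>1$.
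\end{theorem}

Legendrian connected sums satisfy $tb(K\#K')=tb(K)+tb(K')+1$ \cite{EH}, and adding a zig-zag lowers $tb$ by one. The next proposition contains Theorem~\ref{th:contact cork}. The first part of its proof is the usual way of making a surface bundle Stein; compare the appendix of \cite{BV} by Lisi and Wendl.

\begin{proposition}\label{prop:contact cork}
For $m\leq-1$, $C(m)$ has a Stein structure with the following properties.\smallskip\\
$(1)$ $L$ is Legendrian with $tb(L)=-1$.\smallskip\\
$(2)$ $f$ is isotopic to a contactomorphism which is the identity near some point of $L$.
\end{proposition}
\begin{proof}
Identify $\Int\Sigma$ with $(\mathbf{C}/\Z[i])-\{0\}$ so that $a$ corresponds to the real axis. Near the puncture, write the complex coordinate as $e^{-2\pi(s+i\phi)}$ with $\phi\in S^1$. Let $\theta\colon\Int P\to S^1$ be the bundle projection. The monodromy has compact support, so the end of $\Int P$ is a product $\{s\geq s_0\}\times S^1_\phi\times S^1_\theta$. Trivialize the bundle near $\theta_0$ compatibly with this product. Choose a complex structure $j$ on the fibers and a lift $v$ of $\partial_\theta$, both standard on the end and near $\theta_0$.

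There is a function $h$ on $\Int P$ which is strictly subharmonic on every fiber and equals $e^s$ for $s\geq s_0+1$. To construct it on one fiber, take any strictly subharmonic function $h_0$ and a constant $c_0\in(e^{s_0},e^{s_0+1})$. For small $\epsilon>0$, pass from $c_0+\epsilon h_0$ to $e^s$ by a regularized maximum on $s_0\leq s\leq s_0+1$. The same function works on nearby fibers, and the conditions are convex, so a partition of unity in $\theta$ gives $h$. By averaging, we can assume that near $\theta_0$ the function $h$ is independent of $\theta$ and invariant under complex conjugation.

On $\R\times\Int P$, with first coordinate $r$, define an almost complex structure $J$ by $J\partial_r=v$ and $J=j$ on the fibers. We may assume that it induces the given orientation, since we can compose the identification of $\Int\Sigma$ with conjugation. For a constant $\beta>0$, put
\[
\rho=h+\tfrac12\beta r^2,\qquad \lambda=-d\rho\circ J=\beta r\,d\theta-dh\circ J.
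\]
The form $-d(dh\circ J)$ is invariant under translation in $r$, is positive on the fibers, and equals $e^s\,ds\wedge d\phi$ for $s\geq s_0+1$. Hence $d\lambda=\beta\,dr\wedge d\theta-d(dh\circ J)$ tames $J$ when $\beta$ is large.

Choose $\rho_0$ greater than all values of $h$ outside $\{s>s_0+1\}$. Then $\Omega=\{\rho\leq\rho_0\}$ is $I\times P$ with its corners rounded, and $\Delta=\Omega\cap(\R\times a\times\theta_0)$. The Liouville field $\zeta$ of $\lambda$ satisfies $d\rho(\zeta)=d\lambda(\zeta,J\zeta)$, so it is gradient-like for $\rho$. This remains true if we make $\rho$ Morse by a small perturbation in the interior of $\Omega$ and change $\lambda$ accordingly. So $\Omega$ is a Weinstein domain, and Theorem~\ref{th:eliashberg} applies.

Near $r=0$, the contact form on $\partial\Omega$ is $\beta r\,d\theta+(\rho_0-\frac12\beta r^2)\,d\phi$. So this region is
\[
\big([-\delta,\delta]\times T^2,\ \ker(d\phi+\tau\,d\theta)\big),\qquad \tau=\beta r/(\rho_0-\tfrac12\beta r^2).
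\]
The meridians $\{\tau=0,\ \phi=\text{const}\}$ are Legendrian, and their contact framing is the product framing. Slide the attaching circle $\{1\}\times b\times S^1$ through $\{r\geq0\}-L$ to one of them. Add $|m|-1$ small zig-zags and attach a Stein $2$-handle. This makes $C(m)$ Stein.

(1) Along $\Delta$ we have $\lambda(\partial_r)=-dh(v)=0$. Also $\lambda$ vanishes on the tangent vectors of $a$, because $h$ is invariant under the reflection in $a$. So $L$ is Legendrian. It lies on the surface $\partial\Omega\cap\{\theta=\theta_0\}$, which is convex with contact vector field $\partial_\theta$ and dividing set $\{r=0\}$. Since $L$ crosses the dividing set twice, its contact framing is $-1$ relative to $\partial_\theta$. The framing $\partial_\theta$ extends over $\Delta$, so it is the Seifert framing in $\partial C(m)$.

(2) Take a function $\chi(\tau)$ supported in $(-\delta,-\delta/2)$ with integral $1$, and put $\sigma(\tau)=-\tau\chi(\tau)+\int_{-\delta}^{\tau}\chi$. Then $\sigma'+\tau\chi'=0$, so the map
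\[
(\tau,\theta,\phi)\longmapsto(\tau,\ \theta+\chi(\tau),\ \phi+\sigma(\tau))
\]
preserves $d\phi+\tau\,d\theta$. As $\sigma$ goes from $0$ to $1$, this map is the identity outside $(-\delta,-\delta/2)\times T^2$, and so extends to a contactomorphism of $\partial C(m)$. It makes one full turn in the direction of $\partial\Sigma$ and none in the direction of $\theta$. Hence it or its inverse is isotopic to $f$.
\end{proof}

From now on, $f$ denotes this contactomorphism of $\partial C$.

\begin{lemma}\label{lem:N}
$N$ has a Stein structure in which $S$ is Legendrian, with $tb(S)=-1$ relative to the disk $D\times\theta_0$. By attaching two more Stein $2$-handles away from $S$, we can arrange that the core torus is a regular fiber of a cusp neighborhood and meets an embedded sphere transversely in one point.
\end{lemma}
\begin{proof}
Choose coordinates $(x,\vartheta)$ on $\partial\HH$ in which $\partial D=\{x=0\}$, the curves $A_\pm\cap\partial\HH$ are $\{\vartheta=\pm\pi/2\}$, and the endpoint of $\gamma$ has $\vartheta\in\{0,\pi\}$. Regard $\HH\times S^1$ as the disk cotangent bundle of $T^2$, with contact form $\cos\vartheta\,dx+\sin\vartheta\,d\theta$. (Reversing $x$ corrects the orientation if needed.) The three attaching circles are Legendrian, and their contact framings are the product framings. So $N$ is Stein, after adding one zig-zag to the third circle. The knot $S$ bounds a cotangent fiber, so $tb(S)=-1$.

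Attach Stein $2$-handles along another Legendrian $\theta$-circle and along the boundary of another cotangent fiber. We now have $(-1)$-framed handles on both circle factors of $T^2$, which give a cusp neighborhood. The last handle gives the sphere.
\end{proof}

We emphasize that the embedding $C\subset N$ is only smooth. It need not respect the Stein structures. We end this section with the cobordism that will remove the symmetries of the boundary (cf.\ \cite{AR}, \cite{AYi}).

\begin{lemma}\label{lem:cobordism}
Let $M_0$ be a closed connected contact $3$-manifold. There is a cobordism $Q$ from $M_0$ to a hyperbolic $3$-manifold $M$, consisting of a $1$-handle and a Stein $2$-handle, such that $M_0\subset Q$ is a homotopy equivalence and $Q\cup_M-Q\cong M_0\times I$ relative to the boundary.
\end{lemma}
\begin{proof}
Attach a $1$-handle to get $M_0\#S^1\times S^2$. By Myers~\cite{My}, every knot in a closed orientable $3$-manifold is homotopic to a hyperbolic knot. Let $K$ be a hyperbolic knot homotopic to $S^1\times\{pt\}$. Make it Legendrian. By adding zig-zags, every sufficiently negative framing of $K$ is realized by a Stein $2$-handle. All but finitely many of these surgeries are hyperbolic~\cite{Th}, and we choose such a framing. The $2$-handle cancels the $1$-handle homotopically, so $M_0\subset Q$ is a homotopy equivalence.

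The product $Q\times I$ is a cobordism relative to the boundary from $M_0\times I$ to $Q\cup_M-Q$, with one $5$-dimensional $1$-handle and one $2$-handle. Homotopic circles in a $4$-manifold are isotopic, so these handles cancel.
\end{proof}

\section{$W$- and $C$-modifications}\label{sec:modification}
We put the $W^\pm(1)$-modifications of \cite{AY1} into a form which also applies to $C$.

\begin{definition}
A \textit{marked cork} is a triple $(E,\Delta,g)$, where $E$ is a contractible $2$-handlebody, $\Delta\subset E$ is a properly embedded disk with $\pi_1(E-\Delta)\cong\Z$, and $g$ is an orientation-preserving diffeomorphism of $\partial E$. We require that $g$ is the identity near some point of $L=\partial\Delta$, and that $E\cup_{\id}-E$ and $E\cup_g-E$ are diffeomorphic to $S^4$.
\end{definition}

By Lemma~\ref{lem:double}, $(C,\Delta,f^k)$ is a marked cork for every $k$.

The other example we need is the Akbulut cork $(W_1,f_1)$. It is given by a symmetric link of a dotted circle and a $0$-framed circle, and $f_1$ exchanges the two. Let $\Delta$ be the cocore of the $2$-handle, so that $W_1-\nu\Delta=S^1\times D^3$. Isotope $f_1$ to be the identity near a point of $L$. The double of a Mazur manifold is $S^4$. The twisted double is obtained from $W_1$ by attaching a $0$-framed $2$-handle along $f_1(L)$, which is a meridian of the dotted circle, and then a $3$- and a $4$-handle. Cancelling the $1$-handle leaves a $0$-framed unknot, so the twisted double is also $S^4$. In the standard Stein structure on $W_1$, the knot $f_1(L)$ has a Legendrian representative with $tb=0$ (\cite{AM}, cf.\ \cite[Proposition~4.7]{AY1}).

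\begin{definition}
Let $X$ be obtained from a $2$-handlebody $B$ by attaching $2$-handles, and let $(E,\Delta,g)$ be a marked cork. To \textit{modify} one of these handles $K$, we replace $B$ with the boundary sum $B\natural E$, and we replace $K$ with $K\#g(L)$. The sum is taken where $g$ is the identity. The new framing is the sum of the framing of $K$ and the Seifert framing of $g(L)$. A \textit{free} modification replaces $B$ with $B\natural E$ and changes no attaching circle.

Given finitely many modifications at distinct points, with diffeomorphisms $\mathbf{g}=(g_1,g_2,\dots)$, we denote the result by $X(\mathbf{g})$. We write $X(\id)$ when every $g_i$ is replaced by the identity.
\end{definition}

Clearly $X(\mathbf{g})$ is the twist of $X(\id)$ along the corks, pushed slightly into the interior. This identifies $\partial X(\mathbf{g})$ with $\partial X(\id)$. The following is the analogue of \cite[Proposition~4.5]{AY1}.

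\begin{proposition}\label{prop:modification}
$(1)$ $X$ embeds into $X(\id)$ by a homotopy equivalence.\smallskip\\
$(2)$ $X(\mathbf{g})$ embeds into $\Int X$ by a homotopy equivalence. The exterior $R$, together with the identifications of its two ends with $\partial X$ and $\partial X(\id)$, is independent of $\mathbf{g}$.\smallskip\\
$(3)$ The inclusion $\partial X\subset R$ induces isomorphisms on $\pi_1$ and on homology. In particular, $R$ is a homology cobordism.
\end{proposition}
\begin{proof}
We treat a single modification of a handle $K$. Several modifications are handled in the same way in disjoint balls. For a free modification, ignore the disks below.

(1) The core of the handle on $K\#L$ and the disk $\Delta\subset E$ fit together to a disk bounded by $K$ outside $B$, which induces the original framing. A regular neighborhood of $B$, this disk and the other cores is a copy of $X$. The inclusion is a homotopy equivalence because $E$ is contractible.

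(2) Add a collar to $X$. Take a small ball in $X$ centered at a point of $K$. It meets $B$ in a half-ball, and the core of the handle in a half-disk outside $B$. A small ball in $E\cup-E$, centered at a point of $L$ near which $g$ is the identity, meets $E$ and the disk $\Delta\subset-E$ in the same pattern. Form the connected sum $X\#(E\cup-E)$ along these balls, matching the patterns. It contains $B\natural E$, and a disk outside $B\natural E$ bounded by $K\#L$. A regular neighborhood of $B\natural E$, this disk and the other cores is $X(\id)$. Let $R$ be its exterior.

Twisting along $(E,g)$ does not touch $R$. It changes $X(\id)$ into $X(\mathbf{g})$, and the ambient manifold into $X\#(E\cup_g-E)$. The latter is diffeomorphic to $X$ by a map which is the identity outside a ball.

Collapse the punctured $4$-sphere summand to a point. This is a homotopy equivalence onto $X$. On the union of $B\natural E$ and the disks, it collapses a contractible subcomplex, and the image is the union of $B$ and the original cores. Hence $X(\mathbf{g})\subset X$ is a homotopy equivalence.

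(3) By construction, $R$ is obtained from $\partial X\times I$ by gluing on $-E-\nu\Delta$ along a solid torus whose core is a meridian of $\Delta$. The inclusion of this solid torus into $-E-\nu\Delta$ induces isomorphisms on homology, and on $\pi_1$ since $\pi_1(E-\Delta)\cong\Z$. (In the free case, $-E$ is glued on along a $3$-ball.) The claim follows from van Kampen's theorem, excision and duality.
\end{proof}

We call the modification by $(W_1,\Delta,f_1)$ a \textit{$W$-modification}; it is the $W^+(1)$-modification of \cite{AY1}. We call the modification by $(C,\Delta,f^k)$ a \textit{$C^k$-modification}. When $B$ is Stein and $K$ is Legendrian, we use Stein boundary sums and Legendrian connected sums.

\begin{proposition}\label{prop:legendrian}
$(1)$ A $W$-modification raises the contact framing of $K$ by one, relative to the framing of the handle.\smallskip\\
$(2)$ If all the $2$-handles are Stein, they remain so after $C^k$-modifications. The resulting contact structure on the common boundary is independent of $k$.
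\end{proposition}
\begin{proof}
The claims on framings follow from the connected sum formula, since the knots added have $tb=0$ and $tb=-1$, respectively. The map $\id\#f^k\#\cdots\#f^k$ is a contactomorphism of $\partial(B\natural C\natural\cdots\natural C)$. It carries the Legendrian attaching link for the exponent $0$ to the one for the exponent $k$. So it induces a contactomorphism of the surgered manifolds, and this is the identification of the boundaries given by the twist.
\end{proof}

\section{Exotic Stein fillings and exotic embeddings}\label{sec:main}
\subsection{Construction}\label{subsec:construction}

\begin{definition}\label{def:V}
A \textit{Stein presentation} of $V$ is a decomposition of $V$ into a connected compact Stein $4$-manifold $B$ with $H_2(B)=0$ and Stein $2$-handles $K_1,\dots,K_l$ $(l\geq0)$ attached to $B$. Given $n\geq0$, apply $n$ $C^k$-modifications to each $K_i$, and at least one free $C^k$-modification. We denote the result by $V[k]$ $(k\in\Z)$, and say that this family has \textit{weight} $n$.
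\end{definition}

Let $X$ be any $2$-handlebody, and fix $n\geq0$. All boundary sums below are made on the $0$-handle.

\begin{step}\label{step1}
Make the attaching link of $X$ Legendrian in the boundary of the union $X^1$ of the $0$- and $1$-handles. Apply $W$-modifications to each $2$-handle until its contact framing exceeds its framing, and then add zig-zags until the handle is Stein. The result $V$ has a Stein presentation with $B=X^1\natural W_1\natural\cdots\natural W_1$.
\end{step}

\begin{step}\label{step2}
Form the family $V[k]$ of weight $n$, with one free modification. By Proposition~\ref{prop:legendrian}, all $V[k]$ are Stein fillings of one contact manifold $M_0$. We can view Steps~\ref{step1} and~\ref{step2} as a single collection of modifications of $X$. Then $V[k]=X(\mathbf{g})$, where each $g_i$ is $f_1$ or $f^k$. We also have the manifold $X(\id)$, with the same boundary.
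\end{step}

\begin{step}\label{step3}
Take the cobordism $Q$ of Lemma~\ref{lem:cobordism} for $M_0$, and let $(M,\xi)$ be its other end. Put
\[
X[k]=V[k]\cup_{M_0}Q,\qquad X_0=X(\id)\cup_{M_0}Q.
\]
\end{step}

\begin{proposition}\label{prop:properties}
$(1)$ Every $X[k]$ is a Stein filling of $(M,\xi)$.\smallskip\\
$(2)$ $X_0$ and all $X[k]$ are homeomorphic relative to $M$.\smallskip\\
$(3)$ There are embeddings $V[k]\subset X[k]\subset V[k]\subset X$ and $X\subset X_0\subset X$, all of which are homotopy equivalences.\smallskip\\
$(4)$ $X_0$ and all $X[k]$ have the same exterior $R'$ in $X$. The inclusion $\partial X\subset R'$ induces isomorphisms on $\pi_1$ and on homology.
\end{proposition}
\begin{proof}
Claim (1) is clear, and (2) holds because the manifolds differ by cork twists. By Lemma~\ref{lem:cobordism}, $X[k]\cup-Q\cong V[k]$ and $X_0\cup-Q\cong X(\id)$. Together with Proposition~\ref{prop:modification}, this gives (3), and shows that the exterior is $R'=R\cup_{M_0}-Q$. Since $R\subset R'$ is a homotopy equivalence, (4) follows.
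\end{proof}

\subsection{Detecting smooth structures}
Let $Z$ be a closed simply connected oriented $4$-manifold with $b_2^+>1$. We regard its Seiberg-Witten invariant as an element $\SW_Z=\sum_\kappa \SW_Z(\kappa)e^\kappa$ of the group ring of $H_2(Z)$. It is a diffeomorphism invariant up to sign. A class $\kappa$ is \textit{basic} if $\SW_Z(\kappa)\neq0$, and $Z$ has \textit{simple type} if the moduli space of every basic class has dimension $d(\kappa)=0$. We need the following results.

\begin{theorem}\label{th:SW}
\textnormal{(a)} \textnormal{(\cite{Tau})} If $Z$ is symplectic, some coefficient of $\SW_Z$ is $\pm1$.\smallskip\\
\textnormal{(b)} \textnormal{(\cite{KM}, \cite{MST}, \cite{OS})} Let $u\neq0$ be represented by a surface of genus $g\geq1$, and let $\kappa$ be basic. If $u\cdot u\geq0$, or if $Z$ has simple type, then $|\kappa\cdot u|+u\cdot u\leq2g-2$.\smallskip\\
\textnormal{(c)} \textnormal{(\cite{FS1})} If $\kappa$ is basic and $d(\kappa)>0$, then $\kappa\pm3\mathsf{e}$ are basic classes of $Z\#\overline{\mathbf{CP}^2}$, where $\mathsf{e}$ is the exceptional class.\smallskip\\
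\textnormal{(d)} \textnormal{(\cite{FS2})} Let $F$ be a regular fiber of a cusp neighborhood in $Z$, with simply connected complement. Knot surgery on $F$ multiplies $\SW_Z$ by $\Lambda(e^{2F})$, where $\Lambda$ is the symmetrized Alexander polynomial of the knot.\smallskip\\
\textnormal{(e)} \textnormal{(\cite{MMS})} Let $Z^\circ$ be a compact oriented $4$-manifold with boundary $T^3$ and $b_2^+>1$, and let $\mathfrak{s}$ be a spin$^c$ structure on it whose Chern class vanishes on $T^3$. For a primitive $\delta\in H_1(T^3)$, glue in $T^2\times D^2$ so that $\partial D^2$ represents $\delta$. With suitable homology orientations, the sum of the Seiberg-Witten invariants of all extensions of $\mathfrak{s}$ is given by a linear function $H_1(T^3)\to\Z$ of $\delta$.
\end{theorem}

\begin{lemma}\label{lem:closed}
Let $V[k]$ be a family of weight $n$ as in Definition~\ref{def:V}. Then $V[0]$ embeds into a closed simply connected $4$-manifold $Z[0]$ with $b_2^+>1$, so that the manifolds $Z[k]=(Z[0]-\Int V[0])\cup V[k]$ have the following properties.\smallskip\\
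$(1)$ $Z[k]-V[k]$ contains a surface of genus $2$ and self-intersection $2$.\smallskip\\
$(2)$ Some coefficient of $\SW_{Z[k]}$ has absolute value at least $|k|$.\smallskip\\
$(3)$ Let $p$ be a prime not dividing $k$, and let $u\in H_2(V[k])$ be non-zero. Then there is a class $\kappa$ with $\SW_{Z[k]}(\kappa)\not\equiv0\pmod p$ and $|\kappa\cdot u|\geq2n$.
\end{lemma}
\begin{proof}
Repeat the construction of $V[0]$ with $(N,S)$ in place of $(C,L)$, framing $S$ by the disk $D\times\theta_0$. Call the result $U$. Since $tb(S)=-1$, the manifold $U$ is Stein.

By Proposition~\ref{prop:gompf}.(1), $(D\times\theta_0)-\Int\Delta$ is an annulus in $N-\Int C$ from $L$ to $S$, and it matches the framings of these knots. Join each copy of $C$ to $B$ by a $1$-handle running along an arc in this annulus. The remaining strips extend the core of the handle on $K_i\#S\#\cdots\#S$ to a disk bounded by $K_i\#L\#\cdots\#L$. This embeds $V[0]$ into $U$.

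Attach the two extra handles of Lemma~\ref{lem:N} to each copy of $N$. Take the boundary sum with the trace of the $2$-framed right-handed $(2,5)$ torus knot, which is Stein because this knot has a representative with $tb=3$. Embed the resulting Stein manifold into a symplectic manifold $Z[0]$ by Theorem~\ref{th:closing}. The trace gives (1).

Let $F_1,\dots,F_s$ $(s\geq1)$ be the tori $F$ of the copies of $N$. Each is isotopic to a fiber of its own cusp neighborhood and has a dual sphere. So it is non-zero in homology and has simply connected complement. By Proposition~\ref{prop:gompf}.(2) and Theorem~\ref{th:SW}.(d),
\begin{equation}\label{eq:SW}
\SW_{Z[k]}=\pm\,\SW_{Z[0]}\cdot\prod_{\iota=1}^{s}\Lambda_k(e^{2F_\iota})
\end{equation}
under an identification of the homology groups which preserves the classes $F_\iota$. Give this free abelian group a translation-invariant total order. For $k\neq0$, the leading coefficient of \eqref{eq:SW} is $\pm k^s$ times that of $\SW_{Z[0]}\neq0$. This proves (2).

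(3) Since $H_2(B\natural C\natural\cdots\natural C)=0$, the class $u$ runs over some handle $K_i$ with multiplicity $u_i\neq0$. In the twisted copy of $U$, represent $u$ by cores of the $l$ handles together with a chain in the boundary sum to which they are attached. Each $F_\iota$ lies in the boundary of that sum and meets $S$ once. Hence $u\cdot F_\iota=\pm u_i$ for the $n$ tori belonging to $K_i$.

Define the \textit{width} of a non-zero element of $(\Z/p)[H_2(Z[k])]$ as the maximum minus the minimum of $\kappa\cdot u$ over its support. This ring is an integral domain, so widths add under multiplication. The element $\SW_{Z[0]}$ is non-zero modulo $p$ by Theorem~\ref{th:SW}.(a). As $p\nmid k$, the factor $\Lambda_k(e^{2F_\iota})$ has width $4|u\cdot F_\iota|$. So \eqref{eq:SW} has width at least $4n$ modulo $p$, which gives (3).
\end{proof}

\begin{proposition}\label{prop:finite}
For each $j$, only finitely many $X[k]$ are diffeomorphic to $X[j]$, even if we ignore orientations.
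\end{proposition}
\begin{proof}
Put $Y'=-Q\cup_{M_0}(Z[0]-\Int V[0])$. Then $Z[k]\cong X[k]\cup_MY'$ by Lemma~\ref{lem:cobordism}. If $X[k]\cong X[j]$, then $Z[k]$ is obtained by gluing $X[j]$ to $Y'$ by some diffeomorphism of $M$. A closed hyperbolic $3$-manifold has only finitely many isotopy classes of diffeomorphisms, by Mostow rigidity and \cite{GMT}. So these $Z[k]$ fall into finitely many oriented diffeomorphism types. By Lemma~\ref{lem:closed}.(2), $|k|$ is then bounded.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{th:main}.$(1)$--$(4)$ and Theorems~\ref{th:sandwich} and~\ref{th:embedding}]
Take any $n\geq0$. By Proposition~\ref{prop:finite}, there are primes $p_1<p_2<\cdots$ such that $X_0$ and the manifolds $X_i=X[p_i]$ $(i\geq1)$ are mutually non-diffeomorphic. Proposition~\ref{prop:properties} gives the other claims of Theorem~\ref{th:main}.(1)--(4).

For Theorem~\ref{th:sandwich}, use a Stein handle decomposition of $X$, so that Step~\ref{step1} is not needed, and take $n=0$. Then $V[k]\cong X\natural C$, and so $X\subset X_i$. The composition $X\subset X_i\subset X\natural C\subset X\#S^4\cong X$ just shrinks $X$ into its interior. Hence it is homotopic to the identity.

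For Theorem~\ref{th:embedding}, every $Y_i$ is diffeomorphic to $Y\cup_{\partial X}R'$. So (1) follows from Proposition~\ref{prop:properties}.(4). The homeomorphisms $X_i\to X_j$ are the identity on $M$, and so extend to homeomorphisms of the pairs. A diffeomorphism of pairs would restrict to a diffeomorphism $X_i\to X_j$.
\end{proof}

\section{Strengthening the construction}\label{sec:interior}
Proposition~\ref{prop:finite} relies on the boundary, and says nothing about the interiors. We now show that the interiors are distinct when the weight $n$ is large. The point is that a twist by $f^k$ cannot be seen modulo $k$, however the cork is embedded.

\begin{lemma}\label{lem:congruence}
Let $C$ be embedded, with either orientation, in a closed simply connected $4$-manifold $Z$ with $b_2^+>1$. Let $Z'$ be the twist of $Z$ along $(C,f^k)$. Then $\SW_{Z'}(\kappa)\equiv\pm\SW_Z(\kappa)\pmod k$ for every $\kappa$.
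\end{lemma}
\begin{proof}
Let $T$ be the torus $\{0\}\times\partial P$, pushed into $\Int C$. As in the proof of Proposition~\ref{prop:gompf}, $Z'$ is obtained by regluing $\nu T$ so that the new meridian is $\mu\pm k\ell$. Here $\mu$ is the old meridian and $\ell$ is a push-off of $\partial\Sigma$. Both $T$ and the new core torus lie in contractible submanifolds, so they are null-homologous. Hence the spin$^c$ structure $\kappa$, restricted to $Z-\nu T$, has trivial Chern class on the boundary and has exactly one extension to each of $Z$ and $Z'$. These extensions agree outside $C$. Theorem~\ref{th:SW}.(e) gives $\pm\SW_{Z'}(\kappa)=\SW_Z(\kappa)+kc$ for an integer $c$.
\end{proof}

We also recall a standard consequence of the blow-up formula.

\begin{lemma}\label{lem:simple}
Let $Z$ be closed and simply connected with $b_2^+>1$. If it contains a surface of genus $2$ and self-intersection $2$, then it has simple type.
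\end{lemma}
\begin{proof}
Otherwise $Z\#\overline{\mathbf{CP}^2}$ has basic classes $\kappa\pm3\mathsf{e}$. The proper transform of the surface has genus $2$ and self-intersection $1$. One of the two classes pairs with it to at least $3$ in absolute value, contradicting Theorem~\ref{th:SW}.(b).
\end{proof}

By Proposition~\ref{prop:modification}.(1), we may identify $H_2(V)=H_2(V[0])=H_2(V[k])$.

\begin{proposition}\label{prop:no embedding}
Let $V[k]$ and $V'[k]$ be families as in Definition~\ref{def:V}, the second of weight $n$. Let $v\in H_2(V)$ be represented by a surface of genus $g\geq1$ in $V$, with
\begin{equation}\label{eq:n}
2g-2+|v\cdot v|<2n.
\end{equation}
If $p$ and $q$ are distinct primes, then every embedding $V[p]\to V'[q]$, of either orientation, sends $v$ to zero.
\end{proposition}
\begin{proof}
Suppose that the image $u\in H_2(V'[q])$ of $v$ is non-zero. Let $Z'[q]\supset V'[q]$ be the closed manifold of Lemma~\ref{lem:closed}. It has a class $\kappa$ with $|\kappa\cdot u|\geq2n$ whose invariant is non-zero modulo $p$.

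The image of $V[p]$ in $Z'[q]$ contains the copies of $C$ used to define $V[p]$. Twist each of them by $f^{-p}$, and call the resulting closed manifold $\widehat Z$. By Lemma~\ref{lem:congruence}, $\kappa$ is a basic class of $\widehat Z$. The surface of Lemma~\ref{lem:closed}.(1) is not affected by these twists, so $\widehat Z$ has simple type by Lemma~\ref{lem:simple}.

On the other hand, $\widehat Z$ contains $V[0]$, and hence $V$. So $u$ is represented in $\widehat Z$ by a surface of genus $g$ and self-intersection $\pm v\cdot v$. Theorem~\ref{th:SW}.(b) gives $|\kappa\cdot u|\leq2g-2+|v\cdot v|<2n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}.$(5)$]
Every connected covering space $\widetilde X$ of $X$ inherits a handle decomposition, possibly infinite. The modifications are local and the corks are simply connected. So the corresponding covers of $V$ and $V[k]$ are obtained from $\widetilde X$ by performing all lifts of the modifications.

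For a compact connected subhandlebody $A\subset\widetilde X$, let $V_A$ and $V_A[k]$ be the corresponding parts of these covers. They include all corks summed to the $0$-handles of $A$, and a cork whose $2$-handle is not in $A$ counts as a free modification. The Legendrian attaching circles and their contact framings lift. Hence $V_A$ has a Stein presentation, and $V_A[k]$ is a family of weight $n$. As $A$ grows, these parts exhaust the covers. There are no $3$-handles, so their second homology groups inject into those of the covers.

Choose $\widetilde X$ with $H_2(\widetilde X)\neq0$. Then choose $A$, a non-zero class $v\in H_2(V_A)$, and a surface of genus $g\geq1$ in $V_A$ representing $v$. These choices involve only Step~\ref{step1}. Now fix $n$ satisfying \eqref{eq:n}, and carry out Steps~\ref{step2} and~\ref{step3} with this $n$.

Suppose that $p\neq q$ are primes and that an embedding $X[p]\to X[q]$ is a homotopy equivalence. By Proposition~\ref{prop:properties}.(3), we get an embedding $V[p]\to V[q]$ which is a homotopy equivalence. It lifts to an embedding of the chosen cover of $V[p]$ into some cover of $V[q]$, and the lift is again a homotopy equivalence. By compactness, the lift maps $V_A[p]$ into $V_{A'}[q]$ for some compact connected subhandlebody $A'$ of the latter cover of $X$. It does not kill $v$, which contradicts Proposition~\ref{prop:no embedding}.

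A diffeomorphism between the interiors of $X[p]$ and $X[q]$ would give such an embedding, after removing a collar. So the interiors of the $X_i$ $(i\geq1)$ are mutually non-diffeomorphic. At most one of them is diffeomorphic to the interior of $X_0$, and we discard it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Apply Theorem~\ref{th:main} to the $4$-ball, and to the trace of a framed link whose linking matrix is the given form.
\end{proof}

\section{Examples}\label{sec:example}
\subsection{The contractible case}
For $X=D^4$ we have $V[k]\cong C$. So $X[k]=C\cup_{f^k}Q$ is obtained from one fixed Stein cork by attaching a $1$-handle and a Stein $2$-handle, and only the attaching data depend on $k$. All of these contractible manifolds fill the same contact hyperbolic homology sphere, and all embed into $D^4$. Each diffeomorphism type occurs for only finitely many $k$.

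\subsection{Second Betti number one}
Let $X$ be the $D^2$-bundle over $S^2$ with Euler number $-2$. It is already Stein, and \eqref{eq:n} holds with $g=1$ and $n=2$. The manifold $V[k]$ is obtained from $C\natural C\natural C$ by attaching a $(-2)$-framed $2$-handle along $f^k(L)\#f^k(L)$, which lies in the first two summands. The $V[p]$ with $p$ prime are mutually homeomorphic simply connected Stein fillings of one contact $3$-manifold. Each of them embeds into $X$ by a homotopy equivalence. Nevertheless, every embedding $V[p]\to V[q]$ $(p\neq q)$ is zero on $H_2$.

\subsection{Rational homology balls}
Let $X$ be a $2$-handlebody with $b_1=b_2=0$ whose fundamental group has a subgroup of finite index $d\geq2$. The corresponding cover has Euler characteristic $d$, and so has $b_2\geq d-1$. Thus Theorem~\ref{th:main}.(5) applies. We get infinitely many mutually homeomorphic rational homology ball Stein fillings of one contact $3$-manifold, with mutually non-diffeomorphic interiors.

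\begin{remark}
The hypothesis of Theorem~\ref{th:main}.(5) fails only if $X$ is aspherical and every subgroup of $\pi_1(X)$ has trivial second homology. In that case the first claim of (5) can fail for our construction: the contractible examples above all embed into $D^4$, and hence into one another. Whether their interiors are diffeomorphic is left open here.
\end{remark}

\end{document}
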